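# The stable range of symplectic groups: slope 1 and the obstruction at $\mathbb F_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a commutative ring of finite stable rank. We prove that the groups $\mathrm{Sp}_{2n}(R)$ satisfy homological stability of slope 1 with $\mathbb Z[1/2]$ coefficients, and with integer coefficients if $\mathbb F_2$ is not a quotient of $R$. If $\mathbb F_2$ is a quotient of $R$, we construct an infinite family of unstable classes which shows that the slope $2/3$ of Sierra and Wahl is optimal. We also prove slope 1 stability away from 2 for general linear groups over every ring of finite stable rank.

## 1. Introduction

A sequence of groups $G_n$ has *stability of slope $\lambda$* if there is a constant $c$ such that $H_d(G_{n+1},G_n)=0$ for $d\le\lambda n-c$.

### Previous results

For $G_n=\mathrm{Sp}_{2n}(R)$, slope $1/2$ was proved by Charney [Ch] for Dedekind domains and by Mirzaii and van der Kallen [MvdK] for rings of finite unitary stable rank. Sierra and Wahl [SW] improved this to $2/3$. For a principal ideal domain they obtain
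$$H_d(\mathrm{Sp}_{2n+2}(R),\mathrm{Sp}_{2n}(R);\mathbb Z)=0\quad\text{for } d\le 2n/3. \tag{1}$$
Theirs is the best known general range; see [MPP, §6]. Larger slopes were known in special cases: slope 1 for fields other than $\mathbb F_2$ [SpW], slope 2 for local rings with infinite residue field [Sch], and slope 1 for $R=\mathbb Z$ with rational coefficients, by Borel's analytic method [Ts].

For $\mathrm{GL}_n(R)$ over an arbitrary ring of finite stable rank, the known slope is van der Kallen's $1/2$ [vdK]. Slope 1 with $\mathbb Z[1/2]$ coefficients was proved by Kupers, Miller and Patzt [KMP] for the integers, Gaussian integers and Eisenstein integers. Bernard, Miller and Sroka [BMS] extended it to rings with invariant basis number whose stably free modules are free and whose complexes of partial bases are Cohen–Macaulay. Wang [Wa] showed that the optimal slope for $\mathrm{GL}_n(\mathbb Z)$ and $\mathrm{GL}_n(\mathbb F_2)$ with $\mathbb F_2$ coefficients is $2/3$.

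### New results

Write $\mathrm{sr}(R)$ for the Bass stable rank. It is 1 for semilocal rings and at most $\dim R+1$ for commutative Noetherian rings.

**Theorem A.** *Let $R$ be a commutative ring with $s=\mathrm{sr}(R)<\infty$. Put $t=0$ if $s\le2$, and $t=\lfloor s/2\rfloor$ otherwise. Put $\Lambda=\mathbb Z[1/2]$ if $\mathbb F_2$ is a quotient of $R$, and $\Lambda=\mathbb Z$ otherwise. Then*
$$H_d(\mathrm{Sp}_{2n+2}(R),\mathrm{Sp}_{2n}(R);\Lambda)=0\quad\text{for } d\le n-t.$$

For every Dedekind domain, therefore, $H_d(\mathrm{Sp}_{2n}(R);\Lambda)\to H_d(\mathrm{Sp}_{2n+2}(R);\Lambda)$ is surjective for $d\le n$ and bijective for $d<n$.

**Theorem B.** *For every $m\ge1$, the map*
$$H_{2m}(\mathrm{Sp}_{6m}(\mathbb Z),\mathrm{Sp}_{6m-2}(\mathbb Z);\mathbb F_2)\to H_{2m}(\mathrm{Sp}_{6m}(\mathbb F_2),\mathrm{Sp}_{6m-2}(\mathbb F_2);\mathbb F_2)$$
*is nonzero. Hence $H_{2m}(\mathrm{Sp}_{6m}(R),\mathrm{Sp}_{6m-2}(R);\mathbb F_2)\ne0$ for every commutative ring $R$ having $\mathbb F_2$ as a quotient.*

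Together with [SW], these theorems determine exactly when the slope $2/3$ can be improved.

**Corollary.** *Let $R$ be commutative of finite unitary stable rank. The optimal slope of integral homological stability for $\mathrm{Sp}_{2n}(R)$ is exactly $2/3$ if $\mathbb F_2$ is a quotient of $R$, and is at least 1 otherwise.*

For $R=\mathbb Z$, the range (1) is sharp whenever $n=3m-1$. By (1), Theorem B and universal coefficients, the first nonzero integral relative group is in degree $2m$. By Theorem A it is 2-primary torsion.

**Theorem C.** *Let $R$ be any associative ring with $s=\mathrm{sr}(R)<\infty$. Let $F$ be a covariant polynomial functor of degree at most $r$ from finitely generated free $R$-modules to $\mathbb Z[1/2]$-modules. Then*
$$H_d\big(\mathrm{GL}_{n+1}(R),\mathrm{GL}_n(R);F(R^{n+1}),F(R^n)\big)=0\quad\text{for } d<n-s-\lfloor r/2\rfloor .$$

We do not claim that slope 1 is optimal for any particular ring.

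### Methods

For Theorem A we use the complex of all unimodular sequences, together with a version of the non-separating arc complex of [SW]. These complexes are highly connected but have many kinds of stabilizers. We prove stability for all the stabilizers at once, and remove the critical terms of the spectral sequence with explicit cycles, in the spirit of [NS]. The only obstruction is the ring $R/(a^2-a:a\in R)$.

Theorem B uses Randal-Williams's idea that the diagonal of the bar construction controls slopes below 1 [RW], and two relations for $\mathrm{GL}_n(\mathbb F_2)$ found by Wang [Wa], which we reprove directly. We transfer these relations to symplectic groups using opposition complexes.

Theorem C uses the central element $-1$ to halve the usual cost of polynomial coefficients.

## 2. Preliminaries

In §§2–3, $R,s,t,\Lambda$ are as in Theorem A. Let $H=R^2$ with the form $\omega((x,y),(x',y'))=xy'-yx'$, and let $G_n=\mathrm{Sp}(H^n)$. Direct sums of modules with forms are orthogonal. Stabilization adds a summand on the right.

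A *frame* is an ordered basis of a free direct summand. Let $w=(w_1,\dots,w_k)$ be a frame in a module $P$ with a nondegenerate alternating form. Call $(P,w)$ *standard* if $w$ can be completed to a basis of $P$ by $k$ mutually orthogonal vectors $u_1,\dots,u_k$.

By nondegeneracy we may, and always do, choose these vectors so that $\omega(u_i,w_j)=\delta_{ij}$. A standard pair is thus determined up to isometry by the Gram matrix of $w$, and every alternating matrix occurs. Also $P\cong H^k$, since adding suitable combinations of the $u_i$ makes the $w_j$ mutually orthogonal.

The following form of Witt's theorem refines a lemma of [MvdK].

**Lemma 1.** *If $w$ is a frame of length $k$ in $H^g$ and $g-k\ge t$, then $H^g=P\oplus Q$ with $(P,w)$ standard and $Q\cong H^{g-k}$.*

*Proof.* First, $G_n$ is transitive on unimodular vectors when $n\ge t+1$. For $n=1$ this holds because $G_1=\mathrm{SL}_2(R)$. Otherwise $2n\ge s+1$, so the elementary group $E_{2n}(R)$ is transitive, and Vaserstein's lemma [VS, Lemma 5.5] states that $E_{2n}(R)e_1=(E_{2n}(R)\cap G_n)e_1$.

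Now induct on $k$. Write $H^g=P\oplus H^n$ with $(P,(w_1,\dots,w_{k-1}))$ standard and $n\ge t+1$. Write $w_k=p+v$ accordingly. Choose a vector orthogonal to $w_1,\dots,w_{k-1}$ that pairs to 1 with $w_k$, and let $z$ be its $P$-component. With $c=\omega(z,p)$, the vector $(v,c)\in R^{2n+1}$ is unimodular. Since $2n\ge s$, there is $e\in H^n$ such that $v+ce$ is unimodular.

As $\omega(z,e)=0$, the map
$$x\mapsto x+\omega(z,x)e+\omega(e,x)z$$
is an isometry. It fixes $w_1,\dots,w_{k-1}$ and replaces $v$ by $v+ce$. By transitivity we may then assume that $v$ is the first basis vector of $H^n$. Now $(P\oplus H,w)$ is standard. ∎

A frame has *type $(i,l)$* if its span is the orthogonal sum of $H^i$ and a free module of rank $l$. This property depends only on the Gram matrix. For a standard pair $(P,w)$, let $G_n(w)$ be the subgroup of $\mathrm{Sp}(P\oplus H^n)$ fixing every $w_j$.

**Lemma 2.** *Fix a Gram matrix of type $(i,l)$, and put $m=g-i-l$. If $m\ge0$, it is the Gram matrix of a frame in $H^g$. If $m\ge t$, such frames form one $G_g$-orbit, and the stabilizers of such a frame in $(G_{g+1},G_g)$ form a pair isomorphic to $(G_{m+1}(w'),G_m(w'))$, for a standard pair $(P',w')$.*

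*Proof.* For existence, use $H^i\oplus P'\oplus H^m$ with a standard frame $w'$ of length $l$ in $P'$. Suppose $m\ge t$. Transitivity on unimodular vectors shows that the complement of a hyperbolic plane in $H^n$ is isometric to $H^{n-1}$ when $n\ge t+1$. Split off the $i$ hyperbolic planes and apply Lemma 1. This puts any given frame into the form just described. ∎

Adding a summand on the *left* gives a map of pairs $(G_n,G_{n-1})\to(G_{n+1},G_n)$, called the *lower suspension*. The next lemma rests on the symplectic analogue of a relation used for mapping class groups in [GKRW].

**Lemma 3.** *For $n\ge1$, the lower suspension is zero on homology with any constant coefficients.*

*Proof.* The group $\mathrm{Sp}_4(\mathbb Z)$ is generated by the transvections along primitive vectors, which are all conjugate. So $\mathrm{Sp}_2(\mathbb Z)$ surjects onto its abelianization. We can therefore correct the swap of the two summands by an element of $\mathrm{Sp}_2(\mathbb Z)$ to obtain an element $\gamma$ of the commutator subgroup that exchanges the summands.

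Let $\gamma$ act on the outer summands of $H\oplus H^{n-1}\oplus H$. Let $\xi$ be a bar chain of $\mathrm{Sp}(H^{n-1}\oplus H)$ whose boundary lies in the middle group $G_{n-1}$. This group commutes with $\gamma$. The usual homotopy for conjugation shows that, in $G_{n+1}$, the chain $\xi$ differs by a boundary from
$$\gamma\xi\gamma^{-1}\pm(\gamma)\times\partial\xi,$$
where $\times$ is the shuffle product. The first term lies in $\mathrm{Sp}(H\oplus H^{n-1})$. The second is a boundary, because the 1-chain $(\gamma)$ bounds in the symplectic group of the outer summands. ∎

## 3. Proof of Theorem A

Coefficients are in $\Lambda$. Put
$$K_d(n)=H_d(G_{n+1},G_n),\qquad K_d(n;w)=H_d(G_{n+1}(w),G_n(w)).$$
We prove two statements for all $n\ge0$.

- **$(A_n)$** $K_d(n)=0$ for $d\le n-t$.
- **$(B_n)$** For every standard pair $(P,w)$, the natural map $K_d(n)\to K_d(n;w)$ is surjective for $d\le n-t+1$.

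Both are trivial for $d=0$. We induct on $n$. For given $n$, we first prove $(A_n)$. We then prove $(B_n)$ by induction on the length $k$ of $w$, the case $k=0$ being a tautology. We treat the two inductive steps together:

- **Case A:** $k=0$, $P=0$ and $1\le d\le n-t$.
- **Case B:** $k\ge1$ and $1\le d\le n-t+1$.

### 3.1 The complexes

In Case B, an *arc* is a vector $a$ with $\omega(a,w_j)=\delta_{1j}$ for all $j$.

Let $X_r$ be the semi-simplicial set of tuples $\mathbf a=(a_1,\dots,a_q)$ in $P\oplus H^r$ such that $(w,\mathbf a)$ is a frame. In Case B we also require every $a_i$ to be an arc. Let $C_*(X_r)$ be its augmented chain complex, with $q$-tuples in degree $q$.

**Lemma 4.** *The complex $C_*(X_n)$ is exact in degrees $\le d-1$, and $C_*(X_{n+1})$ is exact in degrees $\le d$.*

*Proof.* We use [vdK, Theorem 2.6]. It says that, for a frame $w$ of length $k\ge0$ in $R^\infty$ and $\delta\in\{0,1\}$, the poset of sequences $\mathbf a$ in $R^N+\delta e_{N+1}$ such that $(\mathbf a,w)$ is a frame is $(N-s-k-1)$-acyclic.

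In Case B the arcs form the affine space $u_1+w^\perp$. Here $w^\perp$ is free of rank $k+2r$, with complement $\langle u_1,\dots,u_k\rangle$. So in both cases $C_*(X_r)$ is exact in degrees $\le 2r-s$. Since $s\le2t+2$, this settles Case A.

In Case B it suffices to prove exactness in degrees $\le r-t$ for all $r\ge t$. For $r=t$ this holds because $u_1$ is a vertex. For $r>t$ we have $2r-s\ge r-t$, unless $s=2$ and $r=1$.

In that remaining case we must show that $X_1$ is connected. The vertices $u_1+v$, for $v\in H$, lie in one component, because every vector of $H$ is a sum of unimodular vectors. Any vertex $a$ is congruent modulo $\langle w\rangle$ to a unimodular vector $\sum\alpha_iu_i+v'$. The ring $R/(\alpha_2,\dots,\alpha_k)$ has stable rank at most 2, so there is $v$ for which $(\alpha_2,\dots,\alpha_k,v'-\alpha_1v)$ is unimodular. Then $a$ is adjacent to $u_1+v$. ∎

### 3.2 Principal and negligible tuples

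In Case B put $\tau=w_1-\sum_j\omega(w_1,w_j)u_j$. Then $\tau\perp w$ and $\omega(u_1,\tau)=1$. For $\alpha\in R$ and $v\in H^r$, define the arc
$$a(\alpha,v)=u_1+\alpha\tau+v.$$
These arcs satisfy
$$\omega\big(a(\alpha,v),a(\alpha',v')\big)=\alpha'-\alpha+\omega(v,v'). \tag{2}$$
The arcs $a(\alpha_i,v_i)$, $1\le i\le q$, form a tuple of $X_r$ whenever $(v_2-v_1,\dots,v_q-v_1)$ is a frame. To see this, work modulo $\langle w,u_2,\dots,u_k\rangle$, which contains $\tau$.

Given $q\ge1$, put $r=q$ in Case A and $r=q-1$ in Case B. Let $V=P\oplus H^r$. We call a $q$-tuple $\mathbf a\in X_r$ *principal* under the following condition.

- In Case A: $(V,\mathbf a)$ is standard.
- In Case B: $a_i=a(\alpha_i,v_i)$, and $(H^{q-1},(v_2-v_1,\dots,v_q-v_1))$ is standard.

**Lemma 5.** *Every alternating $q\times q$ matrix is the Gram matrix of a principal tuple. Two principal tuples with the same Gram matrix are related by an isometry of $V$ fixing $w$. The stabilizer of $w$ and a principal tuple in $\mathrm{Sp}(V\oplus H^m)$ is $G_m(w')$, for a standard pair $(P',w')$ with $P'\subset V$. In Case B, $w'$ has length $k+q-2$.*

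*Proof.* Case A is immediate. In Case B, realize $(\beta_{ij})$ by taking $v_1=0$, $\alpha_i=\beta_{1i}$, and $(v_2,\dots,v_q)$ standard with $\omega(v_i,v_j)=\beta_{ij}-\beta_{1j}+\beta_{1i}$.

Given a principal tuple, let $\ell_2,\dots,\ell_q$ be mutually orthogonal vectors completing the $v_i-v_1$ to a basis of $H^{q-1}$. The vectors
$$u_2,\dots,u_k,\ell_2,\dots,\ell_q$$
complete $(w,\mathbf a)$ to a basis of $V$. They are orthogonal to each other and to $w_1$. Projection to $P'=\langle w_1,a_1\rangle^\perp\subset V$ changes them only by multiples of $w_1$, so their projections remain mutually orthogonal.

Hence the projection $w'$ of $(w_2,\dots,w_k,a_2,\dots,a_q)$ is standard in $P'$. The remaining claims follow. ∎

For any $q$-tuple $\mathbf a$, the frame $(w,\mathbf a)$ has type $(0,q)$ in Case A and type $(1,k+q-2)$ in Case B. We call $\mathbf a$ *negligible* under the following condition.

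- In Case A: it has two entries with $\omega(a,a')=1$.
- In Case B: it has three entries with $\omega(a'-a,a''-a)=1$.

For a negligible tuple, $(w,\mathbf a)$ has type $(1,q-2)$ or $(2,k+q-4)$ respectively. In Case B this is because $w_1,a,a'-a,a''-a$ span a copy of $H^2$.

### 3.3 The spectral sequence

Using bar constructions, form the relative hyperhomology complex
$$T=C_*\big(G_{n+1}(w);C_*(X_{n+1})\big)\big/C_*\big(G_n(w);C_*(X_n)\big).$$
Lemma 4 gives $H_d(T)=0$. Filtering by the length of tuples gives a spectral sequence with
$$E^1_{q,j}=H_j\big(G_{n+1}(w),G_n(w);C_q(X_{n+1}),C_q(X_n)\big).$$
In particular $E^1_{0,d}=K_d(n;w)$.

Fix $q\ge1$ and $j\ge0$ with $q+j=d+1$. Take $r$ as in §3.2, and put $m=n-r$. In both cases
$$j\le m-t+1. \tag{3}$$
In particular $m\ge-1$. We use the convention $C_*(G_{-1})=0$, so that $K_0(-1)=\Lambda$.

The group $G_{m+1}$ of the last $m+1$ summands of $H^{n+1}$ fixes $X_r$ pointwise. This gives a filtered chain map
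$$\times:\ C_*(X_r)\otimes C_*(G_{m+1},G_m)\longrightarrow T. \tag{4}$$
Thus a $q$-tuple $\mathbf a\in X_r$ and a class $x\in K_j(m)$ determine a class $\mathbf a\times x\in E^1_{q,j}$.

**Lemma 6.**

1. *The classes $\mathbf a\times x$ with $\mathbf a$ principal generate $E^1_{q,j}$.*
2. *For principal $\mathbf a$, the class $\mathbf a\times x$ depends only on $x$ and the Gram matrix of $\mathbf a$.*
3. *For negligible $\mathbf a\in X_r$, we have $\mathbf a\times x=0$.*

*Proof.* Suppose first that $j\ge1$. Then $m\ge t$ by (3). By Lemma 2, the orbits of $q$-tuples in both $X_n$ and $X_{n+1}$ are classified by their Gram matrices. By Shapiro's lemma and Lemma 5, $E^1_{q,j}$ is a direct sum of groups $K_j(m;w')$, one for each matrix.

Statement 1 now follows from $(B_m)$ and (3). This use of $(B_m)$ is allowed by the induction: either $m<n$, or we are in Case B with $q=1$ and $w'$ has length $k-1$.

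Statement 2 holds because the isometry of Lemma 5 lies in $G_n(w)$ and commutes with $G_{m+1}$.

If $\mathbf a$ is negligible, then $r\ge2$, so $m+1<n$. By Lemma 2, the summand containing $\mathbf a\times x$ has the form $K_j(m+1;w'')$. It vanishes by (3), $(A_{m+1})$ and $(B_{m+1})$.

Now suppose $j=0$. Then $E^1_{q,0}$ is the free module on the orbits of $q$-tuples in $X_{n+1}$, modulo the orbits meeting $X_n$. Since $m+1\ge t$, these orbits are classified by Gram matrices. If $m\ge0$, they all meet $X_n$, and the group is zero. If $m=-1$, every orbit has a principal representative, and negligible orbits meet $X_n$ by Lemma 2. All three statements follow. ∎

### 3.4 Polygons

In Case B, a *polygon* is a cyclic sequence of arcs $p_i=a(\alpha_i,v_i)$, $i\in\mathbb Z/N$, such that $v_i\in H$ and every side $h_i=v_{i+1}-v_i$ is unimodular. The following lemma is the only place where the choice of $\Lambda$ matters.

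**Lemma 7.** *Let $S$ be a function from $R$ to a $\Lambda$-module. If $\sum_iS(\omega(p_i,p_{i+1}))=0$ for every polygon, then $S=0$.*

*Proof.* Take unimodular vectors $h_1,\dots,h_N\in H$ with sum zero, and put $A=\sum_{i<j}\omega(h_i,h_j)$. A polygon with these sides has $\sum_i\omega(v_i,v_{i+1})=A$. By (2), we can choose the $\alpha_i$ to make the numbers $\omega(p_i,p_{i+1})$ any prescribed elements with sum $A$. Therefore
$$\sum_iS(\beta_i)=0\quad\text{whenever}\quad\sum_i\beta_i=A. \tag{5}$$

The sides $(1,0),(-1,0)$ give $S(-\beta)=-S(\beta)$. The sides $(1,0),(0,1),(-1,-1)$ have $A=1$, so they give
$$S(\beta)+S(\beta')=S(\beta+\beta'-1).$$
Hence $\psi(\beta)=S(\beta+1)$ is additive, and (5) becomes $\psi(A-N)=0$. The first example now gives $\psi(2)=0$.

For unimodular $(a,b)$, the four sides
$$(a,b),\quad(-a,-1),\quad(1,1-b),\quad(-1,0)$$
have $A=(a-1)(b-1)$. Taking $b=1+ca$ gives $\psi(c(a^2-a))=0$ for all $a,c\in R$. So $\psi$ vanishes on the ideal $J=(a^2-a:a\in R)$.

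Any maximal ideal containing $J$ has residue field $\mathbb F_2$. If $R$ has no such quotient, then $J=R$ and $\psi=0$. Otherwise $2\in J$ gives $2\psi=0$, and 2 is invertible in $\Lambda$. ∎

### 3.5 The critical terms are permanent cycles

Let $Z\subset E^1_{q,j}$ be the submodule of classes represented by cycles of $T$ in filtration $q$. All differentials vanish on $Z$.

**Proposition 8.** *If $q\ge2$, then $Z=E^1_{q,j}$.*

*Proof.* Fix $x\in K_j(m)$. For $c\in C_q(X_r)$, write $\{c\}$ for the class of $c\times x$ modulo $Z$. By (4), $\{c\}=0$ whenever $c$ is a cycle. By Lemma 6, it suffices to prove that $\{\mathbf a\}=0$ for principal $\mathbf a$.

**Case A.** Complete $\mathbf a$ to a basis of $V$ by dual vectors as in §2, and let $a_0$ be their sum. Then $(a_0,\mathbf a)$ is a frame, and $\omega(a_0,a_i)=1$ for all $i\ge1$. Every face of this tuple other than $\mathbf a$ is negligible. Its boundary is a cycle, so $\{\mathbf a\}=0$.

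**Case B, $q\ge4$.** Put $h_i=v_i-v_1$. Choose $\ell$ in the span of the dual vectors $\ell_2,\dots,\ell_q$ such that
$$\omega(\ell,h_2)=\omega(\ell,h_3)=1,\qquad \omega(\ell,h_4)=\omega(h_3,h_4).$$
Then $(\ell,h_2,\dots,h_q)$ is a frame. So, with $a_0=a_1+\ell$, the tuple $(a_0,\mathbf a)$ lies in $X_r$.

A face omitting some $a_i$ with $i\ge2$ contains $a_0$, $a_1$ and one of $a_2,a_3$. It is therefore negligible. The face omitting $a_1$ is negligible because
$$\omega(a_3-a_0,a_4-a_0)=\omega(h_3-\ell,h_4-\ell)=1.$$
Again $\{\mathbf a\}=0$.

**Case B, $q=2$.** Let $S(\beta)$ be the class $\{(a_1,a_2)\}$ of a principal pair with $\omega(a_1,a_2)=\beta$. Every polygon gives a cycle $\sum_i(p_i,p_{i+1})$ of principal pairs in $X_1$. Lemma 7 gives $S=0$.

**Case B, $q=3$.** Let $S(\beta)$ be the class of a principal triple whose first entry is orthogonal to the other two and whose last two entries pair to $\beta$. We claim that a principal triple with Gram matrix $(\beta_{ij})$ has class
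$$S(\beta_{12})+S(\beta_{23})-S(\beta_{13}). \tag{6}$$

Take $v_0=0$ and a standard frame $(v_1,v_2)$ in $H^2$ with $\omega(v_1,v_2)=\beta_{12}$. Let $L$ be the span of its dual vectors. Choose $v_3\in v_1+v_2+L$ with $\omega(v_i,v_3)=\beta_{i3}$ for $i=1,2$. Modulo $L$, these four points are the corners of a unit square. So any three of the arcs $a(0,v_i)$ form a principal triple. The alternating sum of the four triples is a cycle, which proves (6).

Now take a polygon $(p_i)$ in the first summand of $H^2$. Let $(e,f)$ be the basis of the second summand, and put $p=a(0,e)$. Each triple $(p,p_i,p_{i+1})$ is principal: its differences are completed to a basis by $f$ and a vector of the first summand dual to $h_i$. Put
$$c=\sum_i(p,p_i,p_{i+1}),\qquad c'=\partial c=\sum_i(p_i,p_{i+1}).$$
The cycle $c'$ lies in $X_1$.

Represent $x$ by a relative cycle $\xi$. Since $m+1=n-1$, statement $(A_{m+1})$ and (3) show that the lower suspension of $\xi$ equals $\partial\eta$ for some $\eta\in C_*(G_{m+2},G_{m+1})$. Using (4) for both $X_2$ and $X_1$, we obtain, for the appropriate sign, a cycle
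$$c\times\xi\ \pm\ c'\times\eta$$
of $T$. Its second term has filtration 2. Hence $\{c\}=0$.

By (6), after telescoping, $\{c\}=\sum_iS(\omega(p_i,p_{i+1}))$. Lemma 7 gives $S=0$, and (6) finishes the proof. ∎

### 3.6 End of the induction

By Proposition 8, the only differential that can hit $E_{0,d}$ is $d^1$. Since $H_d(T)=0$, the map $d^1:E^1_{1,d}\to K_d(n;w)$ is surjective. Apply Lemma 6(1) with $q=1$.

In Case A, we find that the lower suspension $K_d(n-1)\to K_d(n)$ is surjective. It is zero by Lemma 3, so $(A_n)$ holds.

In Case B, we find that the natural map $K_d(n)\to K_d(n;w)$ is surjective, which is $(B_n)$. This proves Theorem A. ∎

## 4. Proof of Theorem B

All chains in this section are normalized bar chains over $\Bbbk=\mathbb F_2$. Block sum and the shuffle product make
$$\mathbf A=\bigoplus_{n\ge0}C_*(\mathrm{GL}_n(\mathbb F_2)),\qquad \mathbf S=\bigoplus_{n\ge0}C_*(\mathrm{Sp}_{2n}(\mathbb F_2)),\qquad \mathbf S_{\mathbb Z}=\bigoplus_{n\ge0}C_*(\mathrm{Sp}_{2n}(\mathbb Z))$$
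into differential graded (dg) algebras. We call $n$ the *weight*, and write $\sigma$ for the generator in weight 1 and degree 0. The hyperbolic embedding and reduction modulo 2 give algebra maps $\mathbf A\to\mathbf S\leftarrow\mathbf S_{\mathbb Z}$.

For a weight-graded dg algebra $D$ with $D(0)=\Bbbk$, let $BD$ be its reduced bar construction. It is spanned by words $[y_1|\cdots|y_p]$ in elements of positive weight, and such a word has degree $p+\sum|y_i|$. The dual of deconcatenation makes
$$\Delta(D)=\bigoplus_nH^n(BD(n))$$
an algebra. In our examples it is the dual of the stability Hopf algebra of [RW]. We use only its product.

### 4.1 Comparison with general linear groups

**Lemma 9.** *We have $H_d(B\mathbf S(n))=0$ for $d<n$, and the map $\Delta(\mathbf S)\to\Delta(\mathbf A)$ is injective.*

*Proof.* The *opposition complex* of a spherical building consists of its pairs of opposite simplices. Von Heydebreck proved that, for a building of rank $\rho$, this complex is homotopy equivalent to a wedge of $(\rho-1)$-spheres [vH, Theorem 3.1]; see also [Es, §2.2].

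For $G=\mathrm{GL}_n(\mathbb F_2)$ or $\mathrm{Sp}_{2n}(\mathbb F_2)$, the simplices with $p$ vertices form the $G$-set $\coprod G/L$. Here $L$ runs over the standard Levi subgroups
$$\mathrm{GL}_{n_0}\times\dots\times\mathrm{GL}_{n_p},\qquad\text{respectively}\qquad \mathrm{GL}_{n_1}\times\dots\times\mathrm{GL}_{n_p}\times\mathrm{Sp}_{2l},$$
with $n_i>0$, $l\ge0$ and total weight $n$. Face maps merge adjacent blocks.

By Shapiro's lemma and the Eilenberg–Zilber theorem, $B\mathbf A(n)$ computes the hyperhomology of $\mathrm{GL}_n(\mathbb F_2)$ with coefficients in the augmented chains of its opposition complex. A simplex with $p$ vertices is placed in degree $p+1$. Since $\rho=n-1$, we get $H_d(B\mathbf A(n))=0$ for $d<n$.

Similarly, the weight $n$ part of the two-sided bar construction $\mathbf M=B(\Bbbk,\mathbf A,\mathbf S)$ computes the corresponding hyperhomology for $\mathrm{Sp}_{2n}(\mathbb F_2)$. Now a simplex with $p$ vertices is in degree $p$, and $\rho=n$. So $H_d(\mathbf M(n))=0$ for $d<n$.

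The inclusion $B\mathbf A\to B(\mathbf M,\mathbf S,\Bbbk)$ is a quasi-isomorphism. Filter the right $\mathbf S$-module $\mathbf M$ by its submodules of weight $\ge i$. The successive quotients $\mathbf M(i)$ have trivial action. Hence the surjection
$$B(\mathbf M,\mathbf S,\Bbbk)(n)\longrightarrow B\mathbf S(n)$$
has a kernel with filtration quotients $\mathbf M(i)\otimes B\mathbf S(n-i)$, for $1\le i\le n$. By induction on $n$, this kernel has no homology below degree $n$. So $H_d(B\mathbf A(n))\to H_d(B\mathbf S(n))$ is surjective for $d\le n$. Both claims follow. ∎

### 4.2 Relations

Write $\mathrm{sgn}$ for the nonzero homomorphism $\mathrm{GL}_2(\mathbb F_2)=\mathrm{Sp}_2(\mathbb F_2)\cong S_3\to\mathbb F_2$. In $\Delta(\mathbf A)$ and in $\Delta(\mathbf S)$, let $x_1$ be the weight 1 class with $x_1[\sigma]=1$. In $\Delta(\mathbf A)$, define a weight 2 class by the cocycle
$$x_2[g]=\mathrm{sgn}(g),\qquad x_2[\sigma|\sigma]=0.$$

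The following relations are those between the Steenrod squares $\mathrm{Sq}^1$ and $\mathrm{Sq}^2$, as in [Wa].

**Lemma 10.** *In $\Delta(\mathbf A)$ we have $x_1^2=0$ and $x_2^2=x_1x_2x_1$.*

*Proof.* The cocycle $x_1^2$ is the coboundary of the functional dual to $[\sigma^2]$.

For the second relation we use the double cover $2.A_8$ of $A_8\cong\mathrm{GL}_4(\mathbb F_2)$, with central element $z$; see [At]. The 105 transvections correspond to cycle type $2^4$ and lift to involutions. The other 210 involutions correspond to cycle type $2^2$ and lift to elements of order 4. We draw three consequences.

(i) *For $g,h\in\mathrm{GL}_2(\mathbb F_2)$, lifts of $g\oplus1$ and $1\oplus h$ have commutator $z^{\mathrm{sgn}(g)\mathrm{sgn}(h)}$.* The commutator is bimultiplicative, so it suffices to see that it is nontrivial. If $g,h$ are transvections, the lifts are involutions whose product has order 4, so they do not commute.

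(ii) *The cover has unique splittings $\lambda$ over $\mathrm{GL}_3\oplus1$ and $\lambda'$ over $1\oplus\mathrm{GL}_3$.* The group $\mathrm{GL}_3(\mathbb F_2)$ is perfect. Its only nonsplit double cover is $\mathrm{SL}_2(\mathbb F_7)$, which has no noncentral involution.

(iii) *On the middle block $1\oplus\mathrm{GL}_2\oplus1$, we have $\lambda'(g)=\lambda(g)z^{\mathrm{sgn}(g)}$.* The swap of coordinates 1 and 4 exchanges the two copies of $\mathrm{GL}_3$ and centralizes the middle block. By uniqueness, its lift conjugates $\lambda$ to $\lambda'$. Now apply (i) to the blocks $\{1,4\}$ and $\{2,3\}$.

Choose lifts $\tilde g$ with $\tilde1=1$. Define $\mathbb F_2$-valued functions $c,\mu,\mu'$ on their respective domains by
$$\tilde g\tilde h=\widetilde{gh}\,z^{c(g,h)},\qquad \tilde g=\lambda(g)z^{\mu(g)},\qquad \tilde g=\lambda'(g)z^{\mu'(g)}.$$
Define a cochain $f$ of degree 3 on $B\mathbf A(4)$ by
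$$f[(g,h)]=c(g,h),\qquad f[g|\sigma^i]=\mu(g\oplus1_i),\qquad f[\sigma^i|g]=\mu'(1_i\oplus g),$$
and let $f$ vanish on words of length three. We evaluate $\delta f$ on the words of degree 4.

- On $[(g,h,l)]$ it vanishes, because $c$ is a cocycle.
- On $[(g,h)|\sigma^i]$ and $[\sigma^i|(g,h)]$ it vanishes, because $c$ restricts to $\delta\mu$ and $\delta\mu'$.
- On $[g|h]$, both blocks have size 2, since $\mathrm{GL}_1(\mathbb F_2)$ is trivial. The value is $\mathrm{sgn}(g)\mathrm{sgn}(h)$, by (i).
- On $[\sigma|g|\sigma]$ the value is $\mathrm{sgn}(g)$, by (iii).
- On $[g|\sigma|\sigma]$, $[\sigma|\sigma|g]$ and $[\sigma|\sigma|\sigma|\sigma]$ it vanishes.

Thus $\delta f=x_2^2+x_1x_2x_1$. ∎

Let $\varepsilon:\mathrm{Sp}_4(\mathbb F_2)\to\mathbb F_2$ be the sign of the action on the six quadratic refinements of $\omega$ with Arf invariant 1. These refinements form two triples, according to which summand of $H\oplus H$ has Arf invariant 1. Each block $\mathrm{Sp}_2(\mathbb F_2)$ acts as $S_3$ on one triple and trivially on the other. The swap of the summands exchanges the triples, so it is odd. Hence $\varepsilon$ restricts to $\mathrm{sgn}$ on both blocks and on the hyperbolic subgroup $\mathrm{GL}_2(\mathbb F_2)$.

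Define a cochain $x_3$ of degree 3 on $B\mathbf S(3)$ by
$$x_3[g|\sigma]=x_3[\sigma|g]=\varepsilon(g),\qquad x_3[h|\sigma^2]=x_3[\sigma^2|h]=\mathrm{sgn}(h),$$
and let it vanish on words of length one or three. It is a cocycle, because $\varepsilon$ is a homomorphism restricting to $\mathrm{sgn}$ on both blocks. Its restriction to $B\mathbf A$ is $x_1x_2+x_2x_1$.

By Lemma 9 we may check relations after restricting to $\Delta(\mathbf A)$. There Lemma 10 gives $x_1x_3=x_1x_2x_1=x_3x_1$ and
$$x_3^2=(x_1x_2x_1)x_2+x_1x_2^2x_1+x_2x_1^2x_2+x_2(x_1x_2x_1)=x_2^3+x_2^3=0.$$
We have therefore constructed an algebra map
$$E=\Bbbk[x_1,x_3]/(x_1^2,x_3^2)\longrightarrow\Delta(\mathbf S). \tag{7}$$

### 4.3 A detecting algebra

Let $U\subset(B\mathbf S)^*$ be the dg subalgebra whose weight $n$ part consists of the cochains of degree $<n$ and the cocycles of degree $n$. By Lemma 9, the projection $U\to\Delta(\mathbf S)$ is a quasi-isomorphism. So we have dg algebra maps
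$$(B\mathbf S)^*\longleftarrow U\xrightarrow{\ \simeq\ }\Delta(\mathbf S)\longleftarrow E.$$

All these algebras are finite-dimensional in each bidegree. We dualize and apply the cobar construction $\Omega$. For weight-connected objects over a field, $\Omega$ preserves quasi-isomorphisms, as one sees by filtering by word length. The unit and counit of the bar–cobar adjunction are quasi-isomorphisms [LV, Chapter 2]. We obtain a zigzag of dg algebras
$$\mathbf S_{\mathbb Z}\to\mathbf S\xleftarrow{\simeq}\Omega B\mathbf S\to\Omega(U^*)\xleftarrow{\simeq}\Omega(\Delta(\mathbf S)^*)\to\Omega(E^*)=:\mathbf C. \tag{8}$$
Each has a unique nonzero element $\sigma$ of weight 1 and degree 0, and the maps preserve it. Moreover
$$H_*(\mathbf C)=\mathrm{Ext}_E(\Bbbk,\Bbbk)=\Bbbk[\sigma,v],$$
where $v$ has weight 3 and degree 2.

For $D$ in (8), let $D/\sigma$ be the mapping cone of right multiplication by $\sigma$. It is a left dg $D$-module, free on generators $1$ and $\kappa$ with $\partial\kappa=\sigma$. We have
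$$H_d((\mathbf S_{\mathbb Z}/\sigma)(n))=H_d(\mathrm{Sp}_{2n}(\mathbb Z),\mathrm{Sp}_{2n-2}(\mathbb Z)),\qquad H_*(\mathbf C/\sigma)=\Bbbk[v].$$
The zigzag induces a map
$$\rho:H_*(\mathbf S_{\mathbb Z}/\sigma)\to H_*(\mathbf S/\sigma)\to\Bbbk[v].$$
To prove Theorem B, it suffices to show that every $v^m$ lies in the image of $\rho$.

### 4.4 The periodic family

Let $g\in\mathrm{Sp}_4(\mathbb Z)$ be the transvection along a basis vector, so that $\varepsilon(g)=1$. Since $\mathrm{Sp}_6(\mathbb Z)$ is perfect, there is a 2-chain $\zeta$ with $\partial\zeta=(g)\sigma$. Then $y=\zeta+(g)\kappa$ is a cycle of $\mathbf S_{\mathbb Z}/\sigma$ of weight 3 and degree 2.

*We claim that $\rho(y)=v$.* For $D$ in (8), the formula $a+b\kappa\mapsto[a]+[b|\sigma]$ defines a natural map
$$\theta:H_2((D/\sigma)(3))\to H_3(BD(3)).$$
Under the identification $H_*(B\mathbf C)=E^*$, the map $H_3(B\mathbf S(3))\to E^*(3)$ induced by (8) is dual to (7). Therefore
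$$\langle x_3,\theta\rho(y)\rangle=x_3\big([\zeta]+[g|\sigma]\big)=\varepsilon(g)=1.$$
So $\rho(y)\neq0$, and hence $\rho(y)=v$.

Left multiplication by $\sigma$ on $H_*(\mathbf S_{\mathbb Z}/\sigma)$ is the lower suspension. By Lemma 3, $\sigma y=\partial y'$ for some $y'$. The assignment $1\mapsto y$, $\kappa\mapsto y'$ thus defines a left dg module endomorphism $\varphi$ of $\mathbf S_{\mathbb Z}/\sigma$, of weight 3 and degree 2.

Extension of scalars along $D\to D'$ takes $D/\sigma$ to $D'/\sigma$. Along a quasi-isomorphism, it is an equivalence of derived module categories. We can therefore transport $\varphi$ through (8) to an endomorphism $\varphi_{\mathbf C}$ of $\mathbf C/\sigma$ such that $\rho\varphi=\varphi_{\mathbf C}\rho$ on homology.

On homology, $\varphi_{\mathbf C}$ is $\Bbbk[\sigma,v]$-linear and sends $1$ to $v$. It is therefore multiplication by $v$, and
$$\rho(\varphi^m(1))=v^m\ne0\qquad\text{for all } m.$$
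This proves Theorem B. ∎

## 5. Proof of Theorem C

A functor has *degree at most $r$* if its $(r+1)$st cross-effect vanishes. This property is closed under subquotients and extensions. Write $K_d(n;F)$ for the relative group in Theorem C. We induct on $n$, for all $F$ simultaneously. The assertion is empty for $n\le s$.

**Step 1: reduction to even degree.** The natural involution $F(-1)$ splits $F$ as $F^+\oplus F^-$. The central element $-1\in\mathrm{GL}_n(R)$ acts on $H_*(\mathrm{GL}_n(R);F^-(R^n))$ both trivially and by $-1$. So this homology vanishes.

If $r=2m+1$, the $r$th cross-effect of $F$ is additive in each variable, so $-1$ acts on it by $-1$. Hence $F^+$ has degree at most $2m$. We may therefore assume that $F$ has degree at most $2m$ and that $0\le d<n-s-m$.

**Step 2: the spectral sequence.** Let $Y_n$ be the simplicial complex of unordered frames in the dual module $(R^n)^*$. Put its oriented simplices with $p$ vertices in degree $p$. Its augmented chain complex is a retract of the complex of ordered frames. Since $\mathrm{sr}(R^{\mathrm{op}})=s$, it is exact in degrees $\le n-s$ by [vdK, Theorem 2.6].

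As in §3.3, the pair $(Y_{n+1},Y_n)$ gives a spectral sequence with $E^1_{0,d}=K_d(n;F)$ whose abutment vanishes in degree $d$.

Fix $1\le p\le d+1$. Since $p\le n-s$, both general linear groups are transitive on ordered $p$-frames. The pointwise stabilizer of the first $p$ coordinate functionals on $R^p\oplus Q$ is
$$N(Q)\rtimes\mathrm{GL}(Q),\qquad N(Q)=\mathrm{Hom}(R^p,Q).$$
Let $L_j$ be the relative homology of these stabilizers for $Q=R^{n-p+1}$ and $Q=R^{n-p}$, with coefficients $F(R^p\oplus Q)$. There is a relative Hochschild–Serre spectral sequence
$$K_i(n-p;F_c)\Longrightarrow L_{i+c},\qquad F_c(Q)=H_c\big(N(Q);F(R^p\oplus Q)\big). \tag{9}$$

**Step 3: $F_c$ has degree at most $2m+c$.** Let $I$ be the augmentation ideal of the group ring of $N(Q)$. An element $\phi\in N(Q)$ acts by $F(1+\phi)$, and $(1+\phi)(1+\phi')=1+\phi+\phi'$. The $(2m+1)$-fold differences of $F$ on morphisms vanish, so $I^{2m+1}$ annihilates $F(R^p\oplus Q)$.

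The $I$-adic filtration is natural in $Q$. Its quotients $F'$ have degree at most $2m$ and trivial $N(Q)$-action. It suffices to bound the degree of $H_c(N(Q);F'(Q))$.

For $Q=Q_1\oplus\dots\oplus Q_l$, this homology is computed by
$$C_*(N(Q_1))\otimes\dots\otimes C_*(N(Q_l))\otimes F'(Q),$$
using normalized chains. Each cross-effect summand of $F'(Q)$ involves at most $2m$ of the variables. A chain of degree $c$ involves at most $c$ others. So the $l$th cross-effect of $H_c$ vanishes when $l>2m+c$.

**Step 4: the lowest homology of the stabilizers.** Put $j_0=n-p-s-m$, so that $d+1-p\le j_0$. By induction and Step 3,
$$K_i(n-p;F_c)=0\quad\text{for } i<j_0-\lfloor c/2\rfloor.$$
Since $c>\lfloor c/2\rfloor$ for $c\ge1$, the only term of (9) in total degree $\le j_0$ that can be nonzero is $K_{j_0}(n-p;F_0)$. Thus $L_j=0$ for $j<j_0$, and the edge map $L_{j_0}\to K_{j_0}(n-p;F_0)$ is injective.

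The natural map $F\to F_0$ has kernel of degree at most $2m$. Its cokernel is a quotient of $F(R^p\oplus Q)/F(Q)$, so it has degree at most $2m-1$, and is zero if $m=0$. By induction, $K_{j_0-1}(n-p;-)$ vanishes on the kernel and $K_{j_0}(n-p;-)$ vanishes on the cokernel. So $K_{j_0}(n-p;F)\to K_{j_0}(n-p;F_0)$ is surjective. This map factors through the injective edge map, and therefore
$$K_{j_0}(n-p;F)\longrightarrow L_{j_0}\quad\text{is surjective}. \tag{10}$$

**Step 5: conclusion.** The setwise stabilizer of a simplex extends the pointwise stabilizer by the symmetric group $\Sigma_p$, which acts on orientations by the sign. This group commutes with $\mathrm{GL}(Q)$ and fixes $F(Q)\subset F(R^p\oplus Q)$. By (10), it acts trivially on $L_{j_0}$. For $j\le j_0$ we have
$$E^1_{p,j}=(L_j\otimes\mathrm{sign})_{\Sigma_p}.$$
This vanishes for $p\ge2$, because 2 is invertible.

Hence $d^1:E^1_{1,d}\to K_d(n;F)$ is surjective. By Step 4 with $p=1$, so is the lower suspension $K_d(n-1;F)\to K_d(n;F)$.

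This last map is zero by the proof of Lemma 3, with $\gamma$ the swap of the outer summands of $R\oplus R^{n-1}\oplus R$. Indeed, $\gamma$ commutes with the middle group and fixes $F(R^{n-1})$, and the 1-chain $(\gamma)$ bounds in $C_*(\langle\gamma\rangle;\mathbb Z[1/2])$. Thus $K_d(n;F)=0$. ∎
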